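\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{example*}{Example}
\newtheorem{para}[thm]{}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Affine space and reduction modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14R10, 14R20, 11U05}

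\begin{abstract}
We consider the question whether a variety over $\Z$ whose reduction modulo
every prime is an affine space must be an affine space over $\CC$. The answer
is negative. We construct a polynomial with integer coefficients which is a
coordinate over $\F_p$ for every $p$, and whose complex zero set is an exotic
affine space. We then determine, for all large $n$, the possible sets of
characteristics in which an affine scheme of finite type over $\Z$ becomes
isomorphic to $\A^n$. They are the cofinite sets containing $0$ and the
recursively enumerable sets of primes.
\end{abstract}

\maketitle

\section*{Introduction}

Reduction modulo primes is a standard tool in the study of complex affine
space. For instance, a polynomial map with integer coefficients which is
invertible modulo infinitely many primes is invertible over $\CC$, because the
degree of the inverse is bounded independently of the characteristic
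\cite{BCW82}. Recall that a \emph{coordinate} is a component of a polynomial
automorphism. In two variables, the Jung--van der Kulk theorem provides a
similar bound for coordinates, so that they too can be detected modulo primes.
One is led to ask whether this holds in more variables, and whether affine
space itself can be detected in this way: if $X$ is a smooth affine scheme over
$\Z$ such that $X_{\F_p}\simeq\A^n_{\F_p}$ for every $p$, is $X_\CC$ isomorphic
to $\A^n_\CC$?

The geometric form of the question, in which $\Spec\Z$ is replaced by a variety
over a sufficiently large field, has a positive answer. It is a case of the
Generic Equivalence Theorem of Kraft and Russell \cite{KrR14}.

\begin{thm*}
Let $k$ be an algebraically closed field of infinite transcendence degree over
its prime field, and let $X\to Y$ be an affine morphism of $k$-varieties whose
closed fibers are all isomorphic to $\A^n_k$. Then
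$X\times_YU\simeq\A^n\times U$ over $U$, for some dominant \'etale morphism
$U\to Y$.
\end{thm*}

\noindent Their proof realizes the geometric generic fiber as a closed fiber.
This is impossible over $\Z$ and over small fields, and Kraft and Russell left
open whether the assumption on $k$ is needed. The classical exotic example does
not settle the matter either.

\begin{example*}
\emph{The Russell cubic $x+x^2y+z^2+t^3=0$ is not an affine space in any
characteristic.} Over $\CC$ it is smooth and contractible, and Makar-Limanov
\cite{ML96} distinguished it from $\A^3$ by means of its additive group
actions. Crachiola \cite{Cr06} showed that the same obstruction exists over
every field. Thus this exotic structure is already visible modulo each prime.
\end{example*}

We construct exotic structures which disappear modulo every prime. In the first
section, we attach a polynomial $F_g$ to each system $g$ of quadratic forms with
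polynomial coefficients, and we show that $F_g$ is a coordinate when $g$ has
enough zeros. The second section treats the opposite case: if $g$ has only the
trivial zero, then no fiber of $F_g$ is an affine space. The proof uses the
degeneration method which Makar-Limanov \cite{ML01} and Dubouloz \cite{Du07}
applied to Danielewski surfaces and varieties. In the third section, we choose
systems whose zeros come from the Frobenius endomorphism of an elliptic curve.
This answers the above question (see Theorem \ref{thm:family}).

\begin{thm*}
For some $n$ there exists $F\in\Z[x_1,\ldots,x_{n+1}]$ whose reduction modulo
every prime $p$ is a coordinate of $\F_p[x_1,\ldots,x_{n+1}]$, and whose zero
scheme $X$ is smooth over $\Z$, while $X_\CC$ is contractible and not isomorphic
to $\A^n_\CC$.
\end{thm*}

\noindent The same construction shows that the statement of Kraft and Russell
quoted above fails over $\overline{\F}_p$ for every odd $p$.

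More generally, for an affine scheme $X$ of finite type over $\Z$, let
$\chi_n(X)$ be the set of characteristics of the fields $k$ such that
$X_k\simeq\A^n_k$. We call it the \emph{characteristic set} of $X$, as in matroid
theory (see \cite{CV22}). For a property expressed by finitely many polynomial
equations, such a set would be finite or cofinite. Here the answer is quite
different (see Theorem \ref{thm:charsets}).

\begin{thm*}
For every sufficiently large $n$, the sets $\chi_n(X)$ are exactly the sets
containing $0$ and almost all primes, and the recursively enumerable sets of
primes. Each of them is realized by a smooth hypersurface of $\A^{n+1}_\Z$.
\end{thm*}

\noindent For example, some smooth hypersurface is an affine space over
$\overline{\F}_p$ exactly when $p$ is a Mersenne prime. The Diophantine part of
the proof adapts the use of quadratic forms on a product of elliptic curves due
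to Kim and Roush \cite{KiR92} and Eisentr\"ager \cite{Ei04,Ei12}, together with
Denef's definition of $\Z$ in quadratic rings \cite{De75}. Definitions of the
Frobenius map which are uniform in $p$ appear, for other purposes, in
\cite{PPV14}. The dimensions we obtain are very large, and we make no claim
about small values of $n$.

\section{Hypersurfaces attached to systems of quadratic forms}

We look for a polynomial which is written down from a system of equations
alone, but whose completion to an automorphism requires a solution of the
system.

\begin{notation}
We fix a commutative ring $\Lambda$, which will be $\Z$ or $\Z[c]$, and an
element $N\in\Lambda$. We let $g=(g_1,\ldots,g_m)$ be a system of $m\geq1$
quadratic forms in $\nu\geq1$ variables over $R=\Lambda[t_1,\ldots,t_r]$. If $k$
is a field equipped with a homomorphism $\Lambda\to k$, a subscript $k$ denotes
extension of scalars to $k$.
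\end{notation}

\begin{defn}
The system $g$ is \emph{locally isotropic over $k$} if the entries of the vectors
$v\in R_k^\nu$ such that $g(v)=0$ generate the unit ideal of $R_k$. It is
\emph{anisotropic over $k$} if $v=0$ is the only such vector.
\end{defn}

\begin{para}\label{txt:D}
Let $\ell$ be the number of monomials of degree $m$ in $\nu$ variables. For
$1\leq i\leq\ell$ and $1\leq j\leq m$, we introduce a variable $s_{ij}$, an
$m\times\nu$ matrix of variables $b_{ij}$, and a column $z_{ij}$ of $\nu$
variables. We write $z$ for the collection of the $z_{ij}$, and we consider the
polynomial rings
\[
C=R[s_0,s_1,s_2,(s_{ij}),(b_{ij})],\qquad A=C[u_1,u_2,u_3,z].
\]
With $e_1,\ldots,e_m$ the standard basis of $A^m$, we put
\[
q(u)=u_1^2-s_1u_2^2+s_2u_3^2,\qquad
\Gamma=q(u)e_1+\sum_{i,j}\bigl(s_{ij}\,g(z_{ij})+b_{ij}z_{ij}\bigr)\in A^m .
\]
The $m\times\nu$ Jacobian matrix $J_{ij}=\partial\Gamma/\partial z_{ij}$ has its
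entries in $C[z_{ij}]$. For a column $T$ of $\nu$ indeterminates, we expand
\begin{equation}\label{eq:Psi}
\det(J_{i1}T,\ldots,J_{im}T)=\sum_{|\mu|=m}\Psi_{i\mu}T^\mu ,
\end{equation}
and we let $D\in C[z]$ be the determinant of the $\ell\times\ell$ matrix
$(\Psi_{i\mu})$.

The polynomial $D$ is nonzero over every field. To see this, write the $i$-th
monomial as $\prod_jT_{a(i,j)}$, put $s_{ij}=0$, and specialize $b_{ij}$ so that
$b_{ij}T=T_{a(i,j)}e_j$. Then $(\Psi_{i\mu})$ becomes the identity matrix. Note
also that $s_0$ occurs neither in $\Gamma$ nor in $D$.
\end{para}

\begin{defn}
Let $f\in A$ be the product of $N$, of all the variables of $C$ over $\Lambda$,
and of the components $\Gamma_1,\ldots,\Gamma_m$ of $\Gamma$. We put
\[
P=1-4s_1f^2,\qquad \rho=s_1f(2+P),\qquad G=2D\rho\,(u_1-\rho u_2),
\]
and we define
\[
F_g=w_1+(u_3+Gw_1)^2-P^2w_2\in A[w_1,w_2].
\]
\end{defn}

\noindent Both $P$ and $\rho$ belong to $C[\Gamma_1,\ldots,\Gamma_m]$. The
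identity $a(3-4a)^2-1=(a-1)(1-4a)^2$, applied to $a=s_1f^2$, gives
\begin{equation}\label{eq:rho}
\rho^2\equiv s_1\pmod{P^2}.
\end{equation}

\begin{thm}\label{thm:dichotomy}
Let $k$ be a field over $\Lambda$.

(1) If $2N=0$ in $k$, or if $g$ is locally isotropic over $k$, then $F_g$ is a
coordinate of $A_k[w_1,w_2]$.

(2) If $k$ is algebraically closed, $2N\neq0$ in $k$, and $g$ is anisotropic
over $k$, then none of the hypersurfaces $\{F_g=\lambda\}$, $\lambda\in k$, is
isomorphic to an affine space.
\end{thm}

\noindent Assertion (2) is proved in the next section. For (1), we first define
a $\Ga$-action modulo $P^2$, and then we use the zeros of $g$ to lift it piece by
piece.

\begin{para}\label{txt:action}
Given scalars $a$ and $\tau$, let $\theta_{a,\tau}$ be the linear transformation
of $(u_1,u_2,u_3)$ which fixes $x=u_1-au_2$ and replaces $u_2,u_3$ by
\[
u_2'=u_2-2s_2(u_3\tau+ax\tau^2),\qquad u_3'=u_3+2ax\tau .
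\]
We have $\theta_{a,\tau}\theta_{a,\tau'}=\theta_{a,\tau+\tau'}$. In the expression
\[
q=(x^2+2axu_2+s_2u_3^2)+(a^2-s_1)u_2^2
\]
the first bracket is invariant. Hence
\begin{equation}\label{eq:q}
q(\theta_{a,\tau}u)-q(u)=(a^2-s_1)\,\tau\,H(a,\tau,u),
\qquad H=\bigl((u_2')^2-u_2^2\bigr)/\tau ,
\end{equation}
where $H$ is a polynomial satisfying $H(a,-\tau,\theta_{a,\tau}u)=H(a,\tau,u)$.

By \eqref{eq:rho} and \eqref{eq:q}, the $C$-morphism
$(u,z)\mapsto(\theta_{\rho,\tau}u,z)$ preserves $\Gamma$ modulo $P^2$, and so it
also preserves $P$ and $\rho$ modulo $P^2$. It therefore induces a $\Ga$-action
$\Theta_\tau$ on $\Spec A/(P^2)$, which fixes $C[z]$. In particular
$\Theta_{Dw_1}$ is an automorphism of $\Spec A[w_1]/(P^2)$, and
\begin{equation}\label{eq:sigma}
\Theta_{Dw_1}^*(w_1+u_3^2)=\sigma,\qquad\text{where }\sigma=w_1+(u_3+Gw_1)^2 .
\end{equation}
\end{para}

\begin{defn}
An element $\Delta\in C_k[z]$ is \emph{admissible} if there is a vector $\kappa$
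of the same shape as $z$, with entries in $C_k[z]$, such that the substitution
$z\mapsto z+\tau\kappa$ fixes $\kappa$ and $\Delta$ and replaces $\Gamma$ by
$\Gamma+\tau\Delta e_1$, identically in $\tau$.
\end{defn}

\begin{lem}\label{lem:admissible}
If $g$ is locally isotropic over $k$, then $D$ is a finite sum of admissible
elements.
\end{lem}

\begin{proof}
Let $v\in R_k^\nu$ be a zero of $g$, fix $i$, and let
$M_i=(J_{i1}v,\ldots,J_{im}v)$. Since $g(v)=0$, the substitution
$z_{ij}\mapsto z_{ij}+\lambda_jv$, $j=1,\ldots,m$, fixes $M_i$ and adds
$M_i\lambda$ to $\Gamma$. Suppose that $h\in C_k[z]$ involves none of
$z_{i1},\ldots,z_{im}$. Taking $\lambda=\tau h\operatorname{adj}(M_i)e_1$, we see
that $h\det M_i$ is admissible.

By \eqref{eq:Psi} and Cramer's rule, $Dv^\mu=\sum_ih_{i\mu}\det M_i$ for
$|\mu|=m$, where $h_{i\mu}$ is the cofactor of $\Psi_{i\mu}$. This cofactor is
formed from the rows other than the $i$-th, so it involves none of
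$z_{i1},\ldots,z_{im}$. Thus every element of $R_kDv^\mu$ is a sum of admissible
elements. As $v$ and $\mu$ vary, the $v^\mu$ generate the unit ideal of $R_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy} (1)]
If $2N=0$, then $P=1$ and the assertion is clear. Suppose that $g$ is locally
isotropic. To an admissible element $\Delta$, with its vector $\kappa$, we
associate the $C_k[w_1]$-endomorphism
\[
\phi_\Delta:(u,z)\mapsto
\bigl(\theta_{\rho,\Delta w_1}u,\;
z-(\rho^2-s_1)\,w_1H(\rho,\Delta w_1,u)\,\kappa\bigr)
\]
of $\Spec A_k[w_1]$. The vector $\Gamma$ is the sum of a function of $u$ and a
function of $z$, and by \eqref{eq:q} the variations of these two terms cancel.
So $\phi_\Delta$ preserves $\Gamma$, hence $P$ and $\rho$. It also preserves
$\Delta$ and $\kappa$. It follows that $\phi_\Delta$ is an automorphism, whose
inverse is given by the same formula with $-w_1$ in place of $w_1$. By
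\eqref{eq:rho}, its restriction to the subscheme $\{P^2=0\}$ is
$\Theta_{\Delta w_1}$.

Write $D=\sum\Delta_l$ as in Lemma \ref{lem:admissible}, and let $\Phi$ be the
composite of the $\phi_{\Delta_l}$. It preserves $P$ and restricts to
$\Theta_{Dw_1}$ on $\{P^2=0\}$. By \eqref{eq:sigma}, we have
$\Phi^*(w_1+u_3^2)=\sigma+P^2h$ for some $h\in A_k[w_1]$. We absorb $h$ in the
last variable, as is usual in the study of stable coordinates (compare
\cite{BBE03}), by putting $\Phi^*w_2=w_2+h$. Then
\[
\Phi^*(w_1+u_3^2-P^2w_2)=F_g .
\]
Since $P$ does not involve $w_1$, the polynomial $w_1+u_3^2-P^2w_2$ is a
coordinate, and so is $F_g$.
\end{proof}

\noindent The next properties hold whether or not $g$ has zeros. The topological
argument is the one given by Kaliman and Zaidenberg \cite{KZ99} for affine
modifications.

\begin{prop}\label{pro:smooth}
The morphism $F_g:\Spec A[w_1,w_2]\to\A^1_\Lambda$ is smooth. For every
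homomorphism $\Lambda\to\CC$, its complex fibers are contractible.
\end{prop}

\begin{proof}
By \eqref{eq:sigma}, a conjugate of $\partial/\partial w_1$ is a
$\Lambda$-derivation of $A[w_1]/(P^2)$ sending $\sigma$ to $1$. Lift it to a
derivation $\xi$ of the polynomial ring $A[w_1]$, and put $\xi w_2=0$. Then $\xi$
preserves the ideal $(P^2)$ and $\xi F_g\equiv1$ modulo $P^2$. Since
$P^2=-\partial F_g/\partial w_2$, the partial derivatives of $F_g$ generate the
unit ideal, which proves smoothness.

Now work over $\CC$ and let $X=\{F_g=\lambda\}$. We may assume that $N\neq0$. The
hypersurface $Y=\{P=0\}$ of the affine space $V=\Spec A_\CC[w_1]$ is smooth,
because $s_0\,\partial P/\partial s_0=2(P-1)$. It is irreducible, because $P$ is
a primitive quadratic polynomial in $s_0$ whose discriminant is $s_1$ times a
nonzero square. The projection $X\to V$ is an isomorphism over $V\setminus Y$,
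and the scheme-theoretic inverse image of $Y$ is $Y'=Z\times\A^1$, where
$Z=\{P=0,\ \sigma=\lambda\}$. By \eqref{eq:sigma}, an automorphism of $Y$ carries
$Z$ onto the graph $\{w_1=\lambda-u_3^2\}$. So $Y'$ is smooth and connected,
$X\to V$ is transverse to $Y$, and $Y'\to Y$ is a homotopy equivalence.

The Thom isomorphism now shows that
$H_*(X,X\setminus Y')\to H_*(V,V\setminus Y)$ is bijective, and the five lemma
gives $H_*(X)\simeq H_*(V)$. Moreover, $\pi_1(X)$ and $\pi_1(V)$ are both the
quotient of $\pi_1(V\setminus Y)$ by the normal closure of a meridian of $Y$.
Hence $X$ is acyclic and simply connected, that is, contractible.
\end{proof}

\section{Additive group actions on the fibers of $F_g$}

In this section $k$ is algebraically closed and $2N\neq0$ in $k$. We write $A$
and $C$ for $A_k$ and $C_k$. A polynomial ring in at least two variables is
generated by the invariants of its nontrivial $\Ga$-actions. We show that the
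coordinate rings of the fibers of $F_g$ lack this property when $g$ is
anisotropic.

\subsection{Actions in arbitrary characteristic}

\begin{para}\label{txt:facts}
Let $B$ be an affine $k$-domain with a nontrivial $\Ga$-action. We use the
following known facts, for which we refer to \cite{Cr06} and
\cite[Section 2]{Gu14}.

(1) If a nonzero product $bb'$ is invariant, then $b$ and $b'$ are invariant.

(2) The action extends to the localization of $B$ at a nonzero invariant.

(3) Let $B$ carry an exhaustive and separated $\Z$-filtration $(B_d)$ whose
associated graded algebra $\hat B$ is a domain. Assume that, for some finite set
of generators of $B$, each $B_d$ is spanned by monomials in these generators.
Then $\hat B$ admits a nontrivial $\Ga$-action which fixes the leading forms of
all the invariants of $B$.

\noindent The last statement is due to Derksen, Hadas and Makar-Limanov
\cite{DHM01}; see \cite[Theorem 2.6]{Cr06}.
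\end{para}

\subsection{The invariants in the anisotropic case}

\begin{lem}\label{lem:coprime}
The polynomials $P$ and $G$ are coprime.
\end{lem}

\begin{proof}
Since $P\equiv1$ modulo $s_0$, it is coprime to every nonzero polynomial which
does not involve $s_0$. This applies to $D$, $s_1$ and $u_1^2-s_1u_2^2$. By
\eqref{eq:rho}, $\rho$ divides $s_1$ modulo $P$, and $u_1-\rho u_2$ divides
$u_1^2-s_1u_2^2$ modulo $P$.
\end{proof}

\begin{lem}\label{lem:rigid}
If $g$ is anisotropic over $k$, then every $\Ga$-action on $A[P^{-1},w_1]$ which
fixes $P$ and $w_1$ is trivial.
\end{lem}

\begin{proof}
Such an action fixes $1-P=4s_1f^2\neq0$. By \ref{txt:facts} (1), it fixes $C$
and the components of $\Gamma$. Suppose that it is nontrivial. The images of the
variables $u,z$ are then polynomials in the group parameter $\tau$, of maximal
degree $d\geq1$. Let $(\hat u,\hat z)\neq0$ be the vector of their coefficients
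of $\tau^d$, multiplied by a power of $P$ so that its entries lie in $A[w_1]$.
As $\Gamma$ is invariant, the coefficient of $\tau^{2d}$ in its image vanishes,
that is,
\begin{equation}\label{eq:top}
\hat u_1^2e_1-s_1\hat u_2^2e_1+s_2\hat u_3^2e_1
+\sum_{i,j}s_{ij}\,g(\hat z_{ij})=0 .
\end{equation}

Order lexicographically the monomials in the variables of $A[w_1]$ over $R_k$.
If $\hat z_{ij}\neq0$, let $M$ be the largest monomial occurring in its entries,
and let $v\in R_k^\nu$ be the corresponding vector of coefficients. Since
$g(v)\neq0$, the largest monomial of $s_{ij}g(\hat z_{ij})$ is $s_{ij}M^2$. In
the same way, the first three terms of \eqref{eq:top}, when nonzero, have
largest monomials equal to squares multiplied by $1$, $s_1$ and $s_2$
respectively. Thus some term of \eqref{eq:top} is nonzero, and the largest
monomials of the nonzero terms are pairwise distinct. This contradicts
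\eqref{eq:top}.
\end{proof}

\noindent Theorem \ref{thm:dichotomy} (2) is a consequence of the next statement.

\begin{prop}
Suppose that $g$ is anisotropic over $k$, and let $\lambda\in k$. Then
$B=A[w_1,w_2]/(F_g-\lambda)$ is a domain, and the invariants of every nontrivial
$\Ga$-action on $B$ lie in the proper subring $A$.
\end{prop}

\begin{proof}
Give $A$ degree $0$ and $w_i$ degree $i$. The leading form of $F_g-\lambda$ is
$\hat F=G^2w_1^2-P^2w_2$, which is irreducible by Lemma \ref{lem:coprime}. The
induced filtration of $B$ has $B_0=A$, and its graded algebra is the domain
$\hat B=A[w_1,w_2]/(\hat F)$. So $B$ is a domain different from $A$, and
\ref{txt:facts} (3) applies. If a nontrivial action on $B$ had an invariant
outside $A$, we would get a nontrivial action on $\hat B$ fixing a nonzero
homogeneous element $b$ of degree $d>0$.

The variety $\Spec\hat B$ is smooth where $P\neq0$. At a point where $P=0$ we
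also have $Gw_1=0$, and such a point is singular since $\hat F\in(P,Gw_1)^2$. So
$\{P\neq0\}$ is the smooth locus, and it is stable under the action. Along each
of its orbits, $P$ is a polynomial in $\tau$ without zeros, hence a constant.
Therefore $P$ is invariant, and the action extends to
$\hat B[P^{-1}]=A[P^{-1},w_1]$. In this ring $b$ is a multiple of $w_1^d$, so
$w_1$ is invariant by \ref{txt:facts} (1). This contradicts Lemma
\ref{lem:rigid}.
\end{proof}

\section{Reduction modulo primes}

It remains to find systems $g$ whose behavior depends on the characteristic. We
refer to \cite{Si09} for elliptic curves, and to \cite{La05} for the theorems of
Tsen and Springer on quadratic forms.

\subsection{A family whose closed fibers are affine spaces}

\begin{para}\label{txt:descent}
Let $\Lambda=\Z[c]$, $N=c(c-1)$ and $R=\Lambda[t]$. We put
$(c_1,c_2,c_3)=(0,1,c)$, and $d_I=\prod_{i\in I}(t-c_i)$ for
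$I\subset\Omega=\{1,2,3\}$. A triple $(I_1,I_2,I_3)$ of subsets of $\Omega$ is
\emph{balanced} if each element of $\Omega$ lies in an odd number of the $I_i$.
It is \emph{scalar} if either $I_i\in\{\emptyset,\Omega\}$ for all $i$, or
$I_i\in\{\{i\},\Omega\setminus\{i\}\}$ for all $i$. For each balanced triple
which is not scalar, we take four new variables $v_0,\ldots,v_3$ and the two
quadratic equations
\begin{equation}\label{eq:descent}
d_{I_1}v_1^2+c_1v_0^2=d_{I_2}v_2^2+c_2v_0^2=d_{I_3}v_3^2+c_3v_0^2 .
\end{equation}
We let $g$ be the system formed by all these equations.

Let $k$ be a field over $\Lambda$ in which $2N\neq0$. Consider the elliptic
curve $E:y^2=d_\Omega(t)$ and its function field $L=k(E)$, so that
$E(L)=E(k)\oplus\End_k(E)$. Classical $2$-descent provides a homomorphism
\[
\delta:E(L)\to(L^\times/L^{\times2})^3
\]
with kernel $2E(L)$, given by $\delta(X,Y)=(X-c_i)_i$ outside the $2$-torsion.
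In particular $\delta(\mathrm{id})=(t-c_i)_i$. Since $d_I$ is a square in $L$
only for $I=\emptyset$ and $I=\Omega$, a triple is scalar if and only if the
class of $(d_{I_i})_i$ is $1$ or $\delta(\mathrm{id})$.
\end{para}

\begin{lem}\label{lem:descent}
If $\End_k(E)\neq\Z$, then $g$ is locally isotropic over $k$. If $k$ is
algebraically closed and $\End_k(E)=\Z$, then $g$ is anisotropic over $k$.
\end{lem}

\begin{proof}
In the first case $\End_k(E)/\Z$ is a nonzero free abelian group, so there is an
endomorphism $\varphi\notin\Z+2\End_k(E)$. Write $\varphi=(X,Y)$, with
$X\in k(t)$ and $Y\in y\,k(t)$. The divisor of $X-c_i=\varphi^*(t-c_i)$ on $E$ is
divisible by $2$. Hence $X-c_i$ has even order at each finite place of $k(t)$
other than $c_1,c_2,c_3$, and we can write
\[
X-c_i=\lambda_id_{I_i}v_i^2,\qquad\lambda_i\in k^\times,\quad v_i\in k(t)^\times .
\]
In terms of the local parameter $\zeta=t/y$ at the origin, we have
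$t=\zeta^{-2}(1+\cdots)$, so each $t-c_j$ is a square in $k((\zeta))$. As
$\varphi$ fixes the origin, $X-c_i$ is also a square there. Thus $\lambda_i$ is a
square in $k$, and we may take $\lambda_i=1$.

The triple $(I_1,I_2,I_3)$ is balanced, because $\prod(X-c_i)=Y^2$ lies in
$d_\Omega\,k(t)^{\times2}$. It is not scalar, because neither $\varphi$ nor
$\varphi-\mathrm{id}$ lies in $2E(L)$. So $(1,v_1,v_2,v_3)$ solves one of the
systems \eqref{eq:descent}. Rescaling it to a primitive vector over $k[t]$ and
putting the other variables equal to $0$, we obtain a unimodular zero of $g$.

In the second case, we must show that a balanced triple for which
\eqref{eq:descent} has a nonzero solution is scalar. If $v_0=0$, then
$v_1v_2v_3\neq0$ and the $I_i$ coincide, so they all equal $\Omega$. If
$v_0\neq0$, let $X$ be the common value of the $c_i+d_{I_i}(v_i/v_0)^2$. If $X$
is constant, then at least two of the $I_i$ are empty, and the third is
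$\Omega$. Otherwise, since $\prod(X-c_i)$ is a nonzero square in $L$, the
function $X$ is the abscissa of a point of $E(L)=E(k)\oplus\Z\,\mathrm{id}$,
whose image by $\delta$ is $(d_{I_i})_i$. The group $E(k)$ being divisible, this
image is $1$ or $\delta(\mathrm{id})$.
\end{proof}

\begin{thm}\label{thm:family}
For the system $g$ of \ref{txt:descent}, the hypersurface $X=\{F_g=0\}$ is smooth
over $\Z[c]$, its complex fibers are contractible, and the following hold.

(1) For every finite field $k$ and every $c\in k$, the polynomial $F_g$ is a
coordinate over $k$.

(2) If $k$ has characteristic $0$ and $c=-2$, then $X_k$ is not an affine space.

(3) If $k$ has characteristic different from $2$ and $c\in k$ is transcendental
over the prime field, then $X_k$ is not an affine space.
\end{thm}

\begin{proof}
The first assertions follow from Proposition \ref{pro:smooth}. For the others we
combine Theorem \ref{thm:dichotomy} with Lemma \ref{lem:descent}. In (1), either
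$2N=0$ in $k$, or $E$ is an elliptic curve over a finite field, in which case
$\End_k(E)$ has rank $2$ or $4$ by \cite{Ta66}. In (2) and (3) we may assume that
$k$ is algebraically closed, and it suffices to check that $\End_k(E)=\Z$. In (2)
this holds because $j(E)=2^6\cdot7^3/3^2$ is not an algebraic integer. In (3) it
holds because $j(E)$ is transcendental over the prime field \cite{Deu41}.
\end{proof}

\noindent Putting $c=-2$ gives the first theorem announced in the introduction.
Reducing modulo $p$ instead, we get the following.

\begin{cor}
For every odd prime $p$, there is a smooth affine morphism onto the affine line
over $\overline{\F}_p$ whose closed fibers are all affine spaces, and which is
not trivialized by any dominant base change.
\end{cor}

\begin{rem}
For $c=-2$, the least degree of an automorphism over $\overline{\F}_p$ having
$F_g$ as a component tends to infinity with $p$. Otherwise, for infinitely many
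$p$, the degrees of such an automorphism and of its inverse would be bounded
\cite{BCW82}. Their coefficients would solve a fixed system of polynomial
equations over $\Z$, and this system would then have a complex solution.
\end{rem}

\subsection{Equations in endomorphism rings}

Commuting endomorphisms of an elliptic curve generate either $\Z$ or an
imaginary quadratic order. We need a form of Denef's theorem \cite{De75} which is
uniform in this ring. The proof follows his use of Pell equations.

\begin{lem}\label{lem:integers}
There is a finite system of polynomial equations over $\Z$, in an unknown $\xi$
and auxiliary unknowns, with the following properties. For every $\xi\in\Z$ it
has a solution in $\Z$, and in every solution in an imaginary quadratic order
$\mathcal O$ we have $\xi\in\Z$.
\end{lem}

\begin{proof}
We view $\mathcal O$ inside $\CC$, and we let $K$ be its field of fractions. Call
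$\eta$ a \emph{Pell number} if it is the coefficient of $\sqrt3$ in the expansion
of $(a+b\sqrt3)^{24}$, for some $a,b\in\mathcal O$ with $a^2-3b^2=1$. Such an
$\eta$ is an integer. To see this, note that $\varepsilon=a+b\sqrt3$ is a unit of
the abelian field $K(\sqrt3)$. All conjugates of $\varepsilon/\bar\varepsilon$
have modulus $1$, so it is a root of unity. Its order divides $24$, since the
Galois group has exponent $2$. Hence $\varepsilon^{24}$ is real, and so is
$\eta=(\varepsilon^{24}-\varepsilon^{-24})/2\sqrt3$.

Now require that $\eta$ and $\eta\mu$ be Pell numbers, and that
\[
\eta a_1=(2a_2+1)(3a_2+1),\qquad\eta=2\xi a_3,\qquad\xi=\mu^2+\eta a_4 .
\]
The first equation gives $\eta\neq0$, so that $\mu\in\Q\cap\mathcal O=\Z$. The
second gives $|\xi|\leq|\eta|/2$, and then the third gives
$|\operatorname{Im}a_4|\leq1/2$. Since nonreal elements of $\mathcal O$ have
imaginary part at least $\sqrt3/2$ in absolute value, $a_4$ and $\xi$ are
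integers.

Conversely, let $\xi=e^2$ with $e\geq1$, and write
$(2+\sqrt3)^l=x_l+y_l\sqrt3$. Choose a positive multiple $l$ of $24$ such that
$2e^2$ divides $y_l$, and put $\eta=y_l$ and $\mu=y_{el}/y_l$. Modulo $\eta$ we
have $\mu\equiv ex_l^{e-1}$ and $x_l^2\equiv1$, whence $\mu^2\equiv\xi$. The first
equation is solvable by the Chinese remainder theorem. So these conditions can be
met in $\Z$ whenever $\xi$ is a nonzero square. Every integer is of the form
$\xi_1-\xi_2+\xi_3$ with nonzero squares $\xi_i$, and three copies of the
conditions give the required system.
\end{proof}

\begin{para}\label{txt:system}
Fix a standard enumeration of the recursively enumerable sets, and let $\Sigma_a$
be the set of primes in the $a$-th one. By the theorem of Davis, Putnam, Robinson
and Matiyasevich \cite{Ma70}, there is a polynomial $Q$ over $\Z$ such that, for
$a\geq0$ and $b\in\Z$, the equation $Q(a,b,\underline{x})=0$ has an integral
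solution if and only if $b\in\Sigma_a$. Consider the equations
\[
Q(\varphi_1,b,\underline{x})=0,\qquad
\varphi_0^2-e\varphi_0+b=0,\qquad
4b-e^2=1+o_1^2+o_2^2+o_3^2+o_4^2 .
\]
We add a copy of the system of Lemma \ref{lem:integers} for each of these
unknowns except $\varphi_0$, and we require that all the unknowns commute. After
introducing further unknowns, this becomes a finite system $\mathcal S$ in
$\varphi_0,\varphi_1,\varphi_2,\ldots$, made of equations of the three types
\[
\varphi_i=1,\qquad\varphi_i+\varphi_j=\varphi_l,\qquad
\varphi_j\varphi_i=\varphi_l .
\]
For every elliptic curve $E$ and every $\varphi\in\End(E)$, it has the following
property.

\smallskip
$(*)$ \emph{The system $\mathcal S$ has a solution in $\End(E)$ with
$\varphi_0=\varphi$ and $\varphi_1=a$ if and only if $\deg\varphi\in\Sigma_a$.}
\smallskip

\noindent In a solution, $b$, $e$, $\underline{x}$ and the $o_i$ are integers, so
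that $b\in\Sigma_a$ and $e^2<4b$. The second equation is then the minimal
equation of $\varphi$, and $\deg\varphi=b$. Conversely, if $\varphi$ has prime
degree $b$, its trace $e$ satisfies $e^2<4b$, and the four squares theorem
applies.
\end{para}

\subsection{Characteristic sets of affine space}

We now translate $\mathcal S$ into a system of quadratic forms. For this, all the
conditions must be closed conditions on projective varieties, and the solutions
must be defined everywhere.

\begin{para}
Let $E$ be the elliptic curve $y^2=t^3-t$ over $\Z[1/2]$. We regard $y$ as a
morphism $(\eta_0:\eta_1):E\to\PP^1$, with $y=\eta_1/\eta_0$. Using primes for
the second factor of $E\times E$, we define closed subschemes
\begin{align*}
W&=\Bigl\{\sum_{i,j\in\{0,1\}}\eta_i\eta_j'v_{ij}^2=0\Bigr\}
\subset E\times E\times\PP^3,\\
W'&=\{\eta_0\eta_1'v_0^2=\eta_1\eta_0'v_1^2\}\subset E\times E\times\PP^1 .
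\end{align*}

Let $k$ be an algebraically closed field of characteristic $p\neq2$, possibly
$p=0$. On $E_k$, the function $y$ has simple zeros at the three points of order
$2$ and a triple pole at the origin. Put $L=k(E\times E)$. A point
$\alpha\in E(L)$ is a morphism $(E\times E)_k\to E_k$. It can be written uniquely
as $\varphi\epsilon_1+\psi\epsilon_2$ plus a constant, where
$\epsilon_1,\epsilon_2$ are the projections and $\varphi,\psi\in\End(E_k)$. We
call $(\varphi,\psi)$ its \emph{linear part}. Two points $\alpha,\beta\in E(L)$
are \emph{dependent} if the morphism
$(\alpha,\beta):(E\times E)_k\to(E\times E)_k$ is not surjective.
\end{para}

\noindent The first assertion below is a version of the criterion of Kim and
Roush \cite{KiR92}.

\begin{lem}\label{lem:lifting}
(1) If $\alpha$ and $\beta$ are dependent, then $(\alpha,\beta)$ lifts to a
morphism $(E\times E)_k\to W$. If they are not, then $(\alpha,\beta)$ does not
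lift to $W(L)$.

(2) Let $\alpha$ have linear part $(\varphi,0)$ with $\varphi\neq0$. If
$(\alpha,\epsilon_1)$ lifts to $W'(L)$, then $\varphi$ has separable degree $1$.
If $p>0$ and $\pi$ is the Frobenius endomorphism of degree $p$, then
$(\pi\epsilon_1,\epsilon_1)$ lifts to a morphism $(E\times E)_k\to W'$.
\end{lem}

\begin{proof}
(1) In the dependent case, the image of $(\alpha,\beta)$ is a point or a smooth
curve of genus one. Over this image $W$ has a rational section, by Tsen's
theorem in the case of a curve, and the section is regular because $W$ is proper.

In the other case, $(\alpha,\beta)$ is a purely inseparable isogeny onto an
abelian surface $T$, followed by a finite \'etale morphism $T\to(E\times E)_k$.
Choose a point of $T$ above a pair of points of order $2$. The functions $y$ and
$y'$ are local parameters there, so $k(T)$ embeds in $k((y))((y'))$, and the
diagonal form $\langle1,y,y',yy'\rangle$ is anisotropic over $k(T)$. Since
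$[L:k(T)]$ is odd, it remains anisotropic over $L$ by Springer's theorem.

(2) If a lift exists, then $(y\circ\alpha)(y\circ\epsilon_1)$ is a square in $L$.
The inseparable degree of $\varphi$ is odd, so $y\circ\alpha$ has odd order along
exactly $4\deg_s\varphi$ irreducible curves, whereas $y\circ\epsilon_1$ has odd
order along exactly $4$. Hence $\deg_s\varphi=1$. Finally,
$(y\circ\pi)y=y^{p+1}$ is a square. So $(\pi,\mathrm{id})$ lifts to a rational
map from the curve $E_k$ to $W'$, which is a morphism, and we compose it with
$\epsilon_1$.
\end{proof}

\begin{prop}\label{pro:systems}
One can compute from $a$ a system $g^{(a)}$ of quadratic forms over
$\Z[t_1,t_2]$, with numbers of forms and of variables independent of $a$, which
has the following property. Over an algebraically closed field of characteristic
$p\neq2$, it is locally isotropic if $p\in\Sigma_a$, and anisotropic otherwise.
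\end{prop}

\begin{proof}
Let $S=\Z[1/2][t_1,t_2,y_1,y_2]/(y_i^2-t_i^3+t_i)$, so that
$\epsilon_1,\epsilon_2\in E(S)$. For each unknown $\varphi_i$ of $\mathcal S$ we
take two points $\alpha_i,\beta_i$ of $E$, and we impose the following
conditions.

(i) $\alpha_i=\epsilon_1$ for each equation $\varphi_i=1$, and
$\alpha_i+\alpha_j=\alpha_l$ for each equation $\varphi_i+\varphi_j=\varphi_l$.

(ii) The pairs $(\alpha_i,\epsilon_1)$, $(\beta_i,\epsilon_2)$ and
$(\alpha_i+\beta_i,\epsilon_1+\epsilon_2)$ lift to $W$ for all $i$.

(iii) The pair $(\alpha_l+\beta_j,\alpha_i+\epsilon_2)$ lifts to $W$ for each
equation $\varphi_j\varphi_i=\varphi_l$.

(iv) The pair $(\alpha_0,\epsilon_1)$ lifts to $W'$.

(v) $\alpha_1=a\epsilon_1$.

\noindent We include the lifts in the data. These conditions then define a closed
subscheme $V_a$ of a product $\Pi$ of projective spaces over $S$.

Suppose that $V_a(L)\neq\emptyset$. By Lemma \ref{lem:lifting} (1), the pairs in
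(ii) and (iii) are dependent. In such a pair, the linear part of the first member
vanishes on the kernel of the linear part of the second, whenever this kernel is
an elliptic curve. So (ii) says that $\alpha_i$ and $\beta_i$ have linear parts
$(\varphi_i,0)$ and $(0,\varphi_i)$, for one and the same
$\varphi_i\in\End(E_k)$. In (iii) the kernel is the graph of $-\varphi_i$, and we
get $\varphi_l=\varphi_j\varphi_i$. Together with (i) and (v), this shows that the
$\varphi_i$ solve $\mathcal S$, with $\varphi_1=a$. By $(*)$, the degree of
$\varphi_0$ is a prime belonging to $\Sigma_a$. By (iv) and Lemma
\ref{lem:lifting} (2), $\varphi_0$ is purely inseparable. Hence
$p=\deg\varphi_0\in\Sigma_a$.

Conversely, if $p\in\Sigma_a$, then $(*)$ gives a solution of $\mathcal S$ with
$\varphi_0=\pi$ and $\varphi_1=a$. Put $\alpha_i=\varphi_i\epsilon_1$ and
$\beta_i=\varphi_i\epsilon_2$. The pairs in (ii) and (iii) are dependent, and
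Lemma \ref{lem:lifting} provides lifts which are defined everywhere. Thus
$V_a(S_k)\neq\emptyset$.

Conditions (i)--(iv) are given by a fixed finite set of multihomogeneous
equations over $S$. For (v), we compute homogeneous coordinates of $a\epsilon_1$
in $S$ which are not all divisible by any odd prime. Since $pS$ is a prime ideal
for each odd $p$, they represent $a\epsilon_1\in E(L)$ in every characteristic
$p\neq2$. Over $L$, condition (v) is then the vanishing of three $2\times2$
minors. The number and the multidegrees of all these equations do not depend on
$a$.

Embed $\Pi$ in some $\PP^M$ by a Segre--Veronese map whose multidegree bounds
those of the equations. The image of $\Pi$ is cut out by quadrics. Each equation,
multiplied by the monomials of complementary multidegree, gives linear forms on
$\PP^M$, which we square. We obtain quadratic forms over $S$ whose zeros in
$\PP^M(L)$ are the points of $V_a(L)$. Expand the unknowns and the values of
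these forms in the basis $1,y_1,y_2,y_1y_2$ of $S$ over $\Z[1/2][t_1,t_2]$, and
multiply by a power of $2$. This defines $g^{(a)}$, whose zeros over
$R_k=k[t_1,t_2]$ are the zeros of the preceding forms in $S_k^{M+1}$.

If $p\notin\Sigma_a$, then $V_a(L)=\emptyset$ and $g^{(a)}$ is anisotropic. If
$p\in\Sigma_a$, let $\mathfrak m$ be a maximal ideal of $R_k$. Over the semilocal
ring $S_k\otimes_{R_k}(R_k)_{\mathfrak m}$, a point of $V_a(S_k)$ is represented
by a unimodular vector. Clearing denominators outside $\mathfrak m$, we get a
zero of $g^{(a)}$ having an entry outside $\mathfrak m$. So $g^{(a)}$ is locally
isotropic.
\end{proof}

\begin{thm}\label{thm:charsets}
There is an integer $n_0$ such that, for every $n\geq n_0$ and every set $\Sigma$
of characteristics, the following are equivalent.

(1) $\Sigma=\chi_n(X)$ for some affine scheme $X$ of finite type over $\Z$.

(2) Either $\Sigma$ contains $0$ and all but finitely many primes, or $\Sigma$ is
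a recursively enumerable set of primes.

(3) $\Sigma=\chi_n(X)$ for some hypersurface $X\subset\A^{n+1}_\Z$, smooth over
$\Z$, whose equation is a coordinate over every algebraically closed field with
characteristic in $\Sigma$.
\end{thm}

\begin{proof}
Clearly (3) implies (1). Assume (1). By the Nullstellensatz, if
$X_k\simeq\A^n_k$ for some field $k$, the same holds over a finite extension of
the prime field of $k$. We can therefore list the primes in $\Sigma$ by testing
all pairs of polynomial maps over all finite fields. If $0\in\Sigma$, an
isomorphism over a number field reduces to an isomorphism at almost all its
primes. This proves (2).

Assume (2). If $0\in\Sigma$, let $M$ be the product of the primes outside
$\Sigma$, and take the equation $Mx_1-1=0$. Otherwise $\Sigma=\Sigma_a$ for some
$a$. Let $F=F_g$, where $\Lambda=\Z$, $N=1$ and $g=g^{(a)}$. Its number of
variables, say $n_0+1$, is independent of $a$. Adjoining a variable to $R$
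increases this number by one, and preserves both local isotropy and anisotropy.
So we may assume that $F$ has $n+1$ variables.

Let $k$ be algebraically closed of characteristic $p\neq2$. By Theorem
\ref{thm:dichotomy} and Proposition \ref{pro:systems}, $F$ is a coordinate over
$k$ if $p\in\Sigma$, and no fiber of $F$ is an affine space if $p\notin\Sigma$.
In characteristic $2$, $F$ is a coordinate. We take $X=\{F=0\}$ if $2\in\Sigma$.
If $2\notin\Sigma$ we take $X=\{2F-1=0\}$, which is empty in characteristic $2$.
In both cases $X$ is smooth over $\Z$ by Proposition \ref{pro:smooth}.
\end{proof}

\begin{cor}
Fix an odd prime $p$ and an integer $n\geq n_0$. No algorithm decides whether a
smooth hypersurface of $\A^{n+1}_{\F_p}$ is isomorphic to $\A^n$ over
$\overline{\F}_p$, nor whether a polynomial in $\F_p[x_1,\ldots,x_{n+1}]$ is a
coordinate over $\overline{\F}_p$.
\end{cor}

\begin{proof}
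The polynomial $F$ above is computable from $a$. For its reduction modulo $p$,
each of the two properties is equivalent to $p\in\Sigma_a$, and this condition on
$a$ is undecidable by Rice's theorem.
\end{proof}

\end{document}
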